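\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{microtype}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\subset}{\subseteq}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\tG}{\widetilde G}

\begin{document}

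\title{Approximate homomorphisms of quasirandom groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyse the Blum--Luby--Rubinfeld homomorphism test in the low-soundness regime, for a quasirandom domain and an arbitrary target. Let $G$ be a finite group with no nontrivial representation of degree less than $D$, let $H$ be any group, and let $f : G \to H$ satisfy $f(xy) = f(x)f(y)$ for a proportion $\delta$ of all pairs. Then the pullback of $f$ to the universal central extension of $G$ agrees with an affine homomorphism on a proportion $\delta - O(D^{-c})$ of all points. The main term is best possible, and the theorem covers all large nonabelian finite simple groups. We also prove that, in any group, if a set of small tripling contains a sufficiently quasirandom subgroup then its cube contains a coset of the normal closure of that subgroup.
\end{abstract}

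\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

In this paper we describe the maps $f : G \to H$ that respect a small positive proportion of all products, where $G$ is a finite quasirandom group and $H$ is an arbitrary group. The proportion in question,
\[
  \acc(f) = \Prob_{x,y \in G}\big(f(x)f(y) = f(xy)\big),
\]
is the \emph{acceptance probability} of $f$ in the three-query homomorphism test of Blum, Luby, and Rubinfeld~\cite{BLR}. The basic examples are maps that agree with a homomorphism on a dense set, or more generally with \emph{affine homomorphisms} $x \mapsto h\phi(x)$, where $h \in H$ and $\phi$ is a homomorphism. When $\acc(f)$ is close to $1$ the picture is complete for all finite groups.

\begin{theorem}[Ben-Or, Coppersmith, Luby, Rubinfeld~\cite{BCLR}]
\label{thm:BCLR}
Let $G$ and $H$ be finite groups and let $f : G \to H$ satisfy $\acc(f) = \delta > 7/9$. Then $f$ agrees with a homomorphism on a proportion at least $(1+\delta)/2$ of $G$.
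\end{theorem}

The constant $7/9$ cannot be lowered, even for cyclic groups~\cite{BCLR}. It is a long-standing problem to find the groups for which the test remains sound when $\delta$ is small. This is the \emph{low-soundness} or \emph{list-decoding} regime. For maps $\F_2^n \to \F_2^m$, soundness with polynomial bounds is equivalent to the polynomial Freiman--Ruzsa conjecture, now a theorem of Gowers, Green, Manners, and Tao~\cite{GGMT}. Mittal and Roy~\cite{MR} record that the test had been analysed in this regime only for certain abelian groups of bounded exponent.

We solve the problem for quasirandom groups, with optimal soundness and no restriction on the target. Write $\deg(G)$ for the least degree of a nontrivial complex representation of $G$. If $\deg(G) \ge 2$ then $G$ is perfect, and so it has a universal central extension $\sigma : \tG \to G$.

\begin{theorem}
\label{thm:main}
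There is an absolute constant $c > 0$ with the following property. Let $G$ be a finite group with $\deg(G) \ge D \ge 2$, let $H$ be any group, and let $f : G \to H$. Then there is an affine homomorphism $\psi : \tG \to H$ such that
\[
  \Prob_{x \in \tG}\big(f(\sigma(x)) = \psi(x)\big) \ge \acc(f) - O(D^{-c}).
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}[(a)]
\item If the Schur multiplier of $G$ is trivial then $\tG = G$, and $f$ itself agrees with an affine homomorphism. In general we cannot replace $\tG$ by $G$, or affine homomorphisms by homomorphisms (see Section~\ref{sec:examples}).
\item The main term $\acc(f)$ is best possible, and the error term cannot decay faster than a power of $D$. We have not tried to optimize $c$, and the value given by the proof is small.
\end{enumerate}
\end{remark}

By Jordan's theorem $\deg(G) \to \infty$ as $G$ runs through the nonabelian finite simple groups, so Theorem~\ref{thm:main} applies to all of them uniformly. We note two consequences. The first is a polynomial Freiman--Ruzsa theorem for maps defined on simple groups of bounded rank, valid for every $\delta > 0$. The second says that a small part of the multiplication table of a simple group determines the group.

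\begin{corollary}
\label{cor:simple}
There are absolute constants $C, c > 0$ such that the following hold for every nonabelian finite simple group $G$, every group $H$, and every $f : G \to H$ with $\acc(f) = \delta > 0$.
\begin{enumerate}[(1)]
\item If $G$ is of Lie type and rank $r$, then $f \circ \sigma$ agrees with an affine homomorphism on a proportion at least $(\delta/2)^{Cr}$ of $\tG$.
\item If $f$ is a bijection and $\delta \ge C \deg(G)^{-c}$, then $H \cong G$.
\end{enumerate}
\end{corollary}

The main step towards Theorem~\ref{thm:main} is a structure theorem, with polynomial bounds, for approximate groups lying over a quasirandom group. The ambient group is arbitrary.

\begin{theorem}
\label{thm:approx}
Let $K \ge 2$, let $G$ be a finite group with $\deg(G) > K^{258}$, and let $\pi : \Gamma \to G$ be a homomorphism. Let $B$ be a $K$-approximate subgroup of $\Gamma$ with $|B| \le K|G|$ and $|\pi(B)| \ge |G|/K$. Then there is a subgroup $P \trianglelefteq \gen B$ such that
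\begin{enumerate}[(1)]
\item $B$ is covered by $K^{34}$ cosets of $P$,
\item $\pi : P \to G$ is a perfect central extension,
\item $P \subset B^6$.
\end{enumerate}
\end{theorem}

In Theorem~\ref{thm:approx} the quasirandom group is a quotient. Our last theorem treats the case in which it is a subgroup, and here no hypothesis on the size of the set is needed.

\begin{theorem}
\label{thm:closure}
Let $A$ be a finite symmetric subset of a group, with $1 \in A$ and $|A^3| \le K|A|$, where $K \ge 2$. Let $L \subset A^8$ be a subgroup with $\deg(L) > K^{21}$. Then the normal closure of $L$ in $\gen A$ is contained in a translate of $A^3$.
\end{theorem}

The Product Theorem for finite simple groups~\cite{BGT-linear,PS} needs a bound on the rank, and the standard counterexamples in high rank consist of a subgroup and a few further elements. Theorem~\ref{thm:closure} shows that the subgroup in such an example must have a small representation.

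\begin{corollary}
\label{cor:product}
Let $G$ be any finite simple group and let $A$ be a symmetric generating set containing a subgroup $L \ne 1$. Then either $A^3 = G$ or $|A^3| \ge \frac12 \deg(L)^{1/21} |A|$.
\end{corollary}

\subsection{Relation to previous literature}

In the low-soundness regime the test was analysed for maps $\F_2^n \to \F_2$ by Bellare, Coppersmith, H\aa stad, Kiwi, and Sudan~\cite{BCHKS}, for maps $\F_p^n \to \F_p$ by H\aa stad and Wigderson~\cite{HW}, and for maps $\F_p^n \to \F_p^m$ by Samorodnitsky~\cite{Sam}. Polynomial bounds in the last case come from~\cite{GGMT,GGMT2}.

The closest earlier work in the nonabelian case is that of Mittal and Roy~\cite{MR}, who design different tests adapted to particular families. For example, they test for automorphisms of symmetric groups, and with four or more queries for inner automorphisms of finite simple groups. In these tests the target is the group itself and the candidate maps are known explicitly. Moore and Russell~\cite{MoRu} bound $\acc(f)$ when $H$ has representations that are small compared with those of $G$. Gowers and Hatami~\cite{GH} prove an inverse theorem for matrix-valued maps, in which the conclusion is correlation with a representation rather than exact agreement. For general groups, the conclusion of Corollary~\ref{cor:simple}(2) is known when $\delta > 8/9$ by Dr\'apal~\cite{Dra} and when $\delta > 7/9$ by Ivanyos, Le Gall, and Yoshida~\cite{ILY}.

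One could approach Theorem~\ref{thm:approx} through the structure theorem of Breuillard, Green, and Tao~\cite{BGT}, which has recently been given quasipolynomial bounds~\cite{Quant}. However, polynomial bounds are false in that generality (see \cite[Section~3]{EMPS}). They are known for linear groups of bounded dimension~\cite{EMPS} and for nilpotent groups of bounded class and exponent~\cite{Agr}, but our target $H$ need not be of either kind. We use none of these structure theorems.

Two ideas in the proofs come from elsewhere. Fujiwara and Kapovich~\cite{FK} showed that a map with finitely many defects $f(x)f(y)f(xy)^{-1}$ can be modified, on a subgroup of finite index, so that its defects become central. We also centralize the defects, but a direct count of the index would be far too wasteful here. To avoid it we use a technique from the ``affine conjugating trick'' of Eberhard, Murphy, Pyber, and Szab\'o~\cite{EMPS}, in which quasirandomness brings an exponent back down to $6$ at each stage of an induction. They apply it to the conjugates of a subgroup, and that argument is the first step in our proof of Theorem~\ref{thm:closure}.

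Theorem~\ref{thm:closure} in turn strengthens their lemma. Let $Q$ be a $d$-generated finite group with $\deg(Q) > K^{21}$ acting on an abelian group $V$, and let $A \subset V$ be a $Q$-invariant finite symmetric generating set with $1 \in A$ and $|A^3| \le K|A|$. They prove $[V,Q] \subset A^{7d}$. Applying Theorem~\ref{thm:closure} to $AQ \subset V \rtimes Q$ gives $[V,Q] \subset A^6$.

\subsection{Outline of the paper}

Section~\ref{sec:notation} fixes notation and Section~\ref{sec:examples} shows that the various features of our statements are needed. Section~\ref{sec:toolbox} collects the standard facts we use. In Section~\ref{sec:cover} we reduce Theorems~\ref{thm:main} and~\ref{thm:approx} to the case $G = \tG$.

Section~\ref{sec:part1} proves Theorem~\ref{thm:approx}. Call a subgroup of $\Gamma$ \emph{full} if its intersection with $B^6$ maps onto $G$. We show that a full subgroup stays full when it is intersected with a subgroup having few cosets that meet $B^6$. Nothing is lost in this step, so it can be repeated any number of times. It follows that the centralizer of all possible defects is full. This produces a central extension of $G$, which splits, and a Fourier argument shows that the complement is close to $B$.

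Section~\ref{sec:part2} deduces Theorem~\ref{thm:main}. Using the Balog--Szemer\'edi--Gowers theorem and Theorem~\ref{thm:approx}, we cut the graph of $f$ into a few affine pieces and a remainder of small energy. Mixing then bounds $\acc(f)$ by the density of the largest piece, up to a small error. Finally, Section~\ref{sec:closure} proves Theorem~\ref{thm:closure} by a spectral argument.

\section{Notation}
\label{sec:notation}

Implied constants are absolute. Random elements of a finite group are uniform and independent. We write $L^g = g^{-1}Lg$. Norms, inner products, and convolutions are taken with respect to counting measure.

A \emph{$K$-approximate subgroup} is a finite symmetric set $B$ containing $1$ such that $B^2$ is covered by at most $K$ left translates of $B$. The \emph{energy} of a finite subset $A$ of a group is
\[
  E(A) = \|1_A * 1_{A^{-1}}\|_2^2 = \|1_{A^{-1}} * 1_A\|_2^2 .
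\]
The two expressions agree because $ab^{-1} = cd^{-1}$ if and only if $c^{-1}a = d^{-1}b$. Note that $E(A^{-1}) = E(A) \le |A|^3$.

An affine homomorphism can be written either as $x \mapsto h\phi(x)$ or as $x \mapsto \phi'(x)h$, with $\phi$ and $\phi'$ homomorphisms. Every left coset in $G \times H$ of the graph of a homomorphism is the graph of an affine homomorphism.

Every proper subgroup of $G$ has index greater than $\deg(G)$, as one sees from the permutation representation on its cosets. A perfect group is \emph{centrally closed} if all its central extensions split. If $G$ is finite and perfect then $\tG$ is finite and centrally closed (see \cite[Section~5]{Mil} and \cite[Section~33]{Asch}).

\section{Examples}
\label{sec:examples}

In the first three examples $o(1)$ denotes a quantity tending to zero as $\deg(G) \to \infty$, and the acceptance probabilities are computed by Lemma~\ref{lem:mixing}(2).

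\subsection{Sharpness of the main term}

Fix $m \ge 2$ and let $f : G \to \Z/m\Z$ have fibres of sizes as equal as possible. Then $\acc(f) = 1/m + o(1)$. Since $\tG$ is perfect, every affine homomorphism $\tG \to \Z/m\Z$ is constant. The best possible agreement is therefore $1/m + o(1)$.

\subsection{Affine maps are needed}

Let $f : G \to \Z$ equal $1$ on half of $G$ and $2$ on the rest. Then $\acc(f) = 1/8 + o(1)$. The only homomorphism $\tG \to \Z$ is zero, and it agrees with $f \circ \sigma$ nowhere.

\subsection{The covering group is needed}

Let $p \ge 5$ be prime, let $G = \PSL_2(p)$ and $H = \SL_2(p)$, and let $f$ be any section of the quotient map $H \to G$. Define $u : H \to \{\pm1\}$ by $f(\pm x) = u(x)x$. Then $u$ is odd, so it has mean zero, and the pair $(\pm x, \pm y)$ passes the test exactly when $u(x)u(y)u(xy) = 1$. Hence $\acc(f) = 1/2 + o(1)$. Every affine homomorphism $G \to H$ is constant, because $H$ has no subgroup of index $2$, and so it agrees with $f$ at one point at most.

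\subsection{The error term is needed}

Let $n \ge 6$, let $G = \Alt(n)$, and let $H = \Alt(n-1) \times \Z$. Put $f(x) = (x,0)$ for $x \in \Alt(n-1)$, and extend $f$ to an injective map on $G$. Then $\acc(f) \ge n^{-2}$, while $\deg(G) = n-1$. Every nontrivial quotient of $\tG$ has order at least $|G|$, so every affine homomorphism $\tG \to H$ is constant and has agreement at most $1/|G|$. Thus $c \le 2$ in Theorem~\ref{thm:main}, and the dependence on the rank in Corollary~\ref{cor:simple}(1) has no rank-free analogue for alternating groups.

\subsection{A subgroup and one more element}

Let $m \ge 6$, let $n \ge 2m$ be odd, let $L = \Alt(m) \le \Alt(n)$, and let $z = (1\,2\,\cdots\,n)$. Then $A = L \cup \{z^{\pm1}\}$ generates $\Alt(n)$. Since $L \cap L^z$ has index $m$ in $L$, we have $|A^3| = O(m)|A|$. As $\deg(L) = m-1$, Theorem~\ref{thm:closure} and Corollary~\ref{cor:product} are sharp up to the value of the exponent.

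\section{Toolbox}
\label{sec:toolbox}

\subsection{Quasirandomness}

The following facts are due to Gowers~\cite{Gow}; see also~\cite{BNP}.

\begin{lemma}[mixing]
\label{lem:mixing}
Let $G$ be a finite group with $\deg(G) \ge D$, and let $u, v, w : G \to \C$.
\begin{enumerate}[(1)]
\item If $u$ or $v$ has mean zero then $\|u * v\|_2 \le (|G|/D)^{1/2} \|u\|_2 \|v\|_2$.
\item If $|u|, |v|, |w| \le 1$ then
\[
  \big| \E_{x,y}\, u(x)v(y)w(xy) - \E u\, \E v\, \E w \big| \le D^{-1/2}.
\]
\item If $X \subset G$ and $|X| > |G|/D^{1/3}$ then $X^3 = G$.
\end{enumerate}
\end{lemma}

\subsection{Approximate groups}

\begin{lemma}
\label{lem:basic}
Let $B$ be a $K$-approximate subgroup of $\Gamma$, let $L \le \Gamma$, and let $k \ge 1$.
\begin{enumerate}[(1)]
\item $B^k$ is covered by $K^{k-1}$ left translates of $B$.
\item $B^k \cap L$ is covered by $K^{k-1}$ left translates of $B^2 \cap L$.
\item If $B$ meets exactly $r$ left cosets of $L$ then $r\,|B^k \cap L| \le K^k |B|$.
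\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by induction. If $y \in gB \cap L$ then $gB \cap L \subset y(B^2 \cap L)$, which gives (2). For (3), choose $b_1, \dots, b_r \in B$ in distinct left cosets of $L$. The sets $b_i(B^k \cap L)$ are disjoint subsets of $B^{k+1}$, and $|B^{k+1}| \le K^k|B|$ by (1).
\end{proof}

We also need the corresponding facts for sets of small tripling.

\begin{lemma}[see {\cite[Sections~3 and~4]{Hel}}]
\label{lem:tripling}
Let $A$ be a finite nonempty symmetric set with $|A^3| \le K|A|$, let $L$ be a subgroup, and let $k \ge 3$. Then $|A^k| \le K^{k-2}|A|$ and $|A^k \cap L| \le K^{k-1}|A^2 \cap L|$.
\end{lemma}

\subsection{Energy}

\begin{lemma}
\label{lem:energy}
If $A$ and $A'$ are finite subsets of a group then $\|1_A * 1_{A'}\|_2^4 \le E(A)E(A')$.
\end{lemma}

\begin{proof}
We have $\|1_A * 1_{A'}\|_2^2 = \langle 1_{A^{-1}} * 1_A,\ 1_{A'} * 1_{A'^{-1}}\rangle$. Now apply Cauchy--Schwarz.
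\end{proof}

The next statement is Tao's noncommutative Balog--Szemer\'edi--Gowers theorem, applied to the pair $A, A^{-1}$.

\begin{theorem}[{\cite[Theorem~5.4]{Tao}}]
\label{thm:BSG}
There is an absolute constant $C_0 \ge 1$ with the following property. Let $A$ be a finite nonempty subset of a group $\Gamma$ with $E(A) \ge \eta|A|^3$, where $0 < \eta \le 1$, and put $K_0 = (2/\eta)^{C_0}$. Then there are a $K_0$-approximate subgroup $B$ and an element $g \in \Gamma$ such that $|B| \le K_0|A|$ and $|A \cap gB| \ge |A|/K_0$.
\end{theorem}

\section{Passing to the covering group}
\label{sec:cover}

\begin{lemma}
\label{lem:cover-degree}
If $G$ is finite and perfect then $\deg(\tG) \ge \deg(G)^{1/2}$.
\end{lemma}

\begin{proof}
Let $V$ be a nontrivial irreducible representation of $\tG$. The kernel of $\sigma$ acts by scalars, so the conjugation action on $\operatorname{End}(V)$ factors through $G$. This action is nontrivial, since otherwise the perfect group $\tG$ would act on $V$ by scalars and hence trivially. Therefore $\deg(G) \le (\dim V)^2$.
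\end{proof}

\begin{proposition}
\label{prop:reduce-main}
It suffices to prove Theorem~\ref{thm:main} for centrally closed $G$, with the hypothesis $D \ge 2$ relaxed to $D > 1$.
\end{proposition}

\begin{proof}
Since $\sigma$ is a surjective homomorphism, $\acc(f \circ \sigma) = \acc(f)$. Apply the centrally closed case to $f \circ \sigma$, with $D^{1/2}$ in place of $D$. This only halves $c$.
\end{proof}

We will prove Theorem~\ref{thm:approx} in the following form.

\begin{proposition}
\label{prop:closed}
Let $K \ge 2$, let $G$ be a finite centrally closed group with $\deg(G) > K^{129}$, and let $\pi : \Gamma \to G$ be a homomorphism. Let $B$ be a $K$-approximate subgroup of $\Gamma$ with $|B| \le K|G|$ and $|\pi(B)| \ge |G|/K$. Then there is a subgroup $P \trianglelefteq \gen B$ such that $B$ is covered by $K^{34}$ cosets of $P$, the map $\pi : P \to G$ is an isomorphism, and $P \subset B^6$.
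\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:approx}, assuming Proposition~\ref{prop:closed}]
Let
\[
  \widetilde\Gamma = \{(\gamma, x) \in \Gamma \times \tG : \pi(\gamma) = \sigma(x)\},
\]
with projections $p : \widetilde\Gamma \to \Gamma$ and $\widetilde\pi : \widetilde\Gamma \to \tG$. The map $p$ is onto and its kernel is isomorphic to $\ker\sigma$. Hence $\widetilde B = p^{-1}(B)$ is a $K$-approximate subgroup of size $|B|\,|\ker\sigma| \le K|\tG|$. Its image $\widetilde\pi(\widetilde B) = \sigma^{-1}(\pi(B))$ has size at least $|\tG|/K$.

By Lemma~\ref{lem:cover-degree}, Proposition~\ref{prop:closed} applies to $\widetilde\pi$ and $\widetilde B$ and gives a subgroup $\widetilde P$. Put $P = p(\widetilde P)$. Normality and properties (1) and (3) pass from $\widetilde P$ to $P$. Moreover, $P$ is the image of a homomorphism $\iota : \tG \to \Gamma$ with $\pi \circ \iota = \sigma$. So $P$ is perfect, $\pi(P) = G$, and $P \cap \ker\pi = \iota(\ker\sigma)$ is central in $P$.
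\end{proof}

\section{Main proof part 1: approximate groups to subgroups}
\label{sec:part1}

Throughout this section we keep the hypotheses of Proposition~\ref{prop:closed}, and we write $N = \ker\pi$. Lemma~\ref{lem:basic}(3) gives
\begin{equation}
\label{eq:kernel}
  |B^k \cap N| \le \frac{K^k|B|}{|\pi(B)|} \le K^{k+2} \qquad (k \ge 1).
\end{equation}

\subsection{Full subgroups}

Call $L \le \Gamma$ \emph{full} if $\pi(B^6 \cap L) = G$. The group $\Gamma$ is full, because $\pi(B)^3 = G$ by Lemma~\ref{lem:mixing}(3).

\begin{lemma}[intersection lemma]
\label{lem:full}
Let $L, M \le \Gamma$. If $L$ is full and $B^6$ meets at most $K^{32}$ left cosets of $M$, then $L \cap M$ is full.
\end{lemma}

\begin{proof}
Partition $B^6 \cap L$ according to left cosets of $M$. Since $L$ is full, some part $Y$ has $|\pi(Y)| \ge |G|/K^{32}$. For $y \in Y$ we have $y^{-1}Y \subset B^{12} \cap L \cap M$. By Lemma~\ref{lem:basic}(2) it follows that
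\[
  |\pi(B^2 \cap L \cap M)| \ge K^{-11}\,|\pi(B^{12} \cap L \cap M)| \ge |G|/K^{43}.
\]
Since $\deg(G) > K^{129}$, Lemma~\ref{lem:mixing}(3) shows that $\pi(B^2 \cap L \cap M)^3 = G$. Hence $\pi(B^6 \cap L \cap M) = G$.
\end{proof}

Let $W = B^{18} \cap N$. By \eqref{eq:kernel}, $|W| \le K^{20}$.

\begin{lemma}
\label{lem:centralizer}
The centralizer $C_\Gamma(W)$ is full.
\end{lemma}

\begin{proof}
Let $w \in W$. The left cosets $bC_\Gamma(w)$ with $b \in B^6$ correspond bijectively to the conjugates $bwb^{-1}$. These lie in $B^{30} \cap N$, so by \eqref{eq:kernel} there are at most $K^{32}$ of them. Starting from $L = \Gamma$, apply Lemma~\ref{lem:full} with $M = C_\Gamma(w)$ for each $w \in W$ in turn.
\end{proof}

\subsection{Splitting the extension}

By Lemma~\ref{lem:centralizer} we can choose a map $s : G \to B^6 \cap C_\Gamma(W)$ with $\pi(s(x)) = x$ for all $x$. Its defects satisfy
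\[
  s(x)s(y)s(xy)^{-1} \in W \qquad (x, y \in G).
\]
Let $S = \gen{s(G)}$ and let $Z \le S \cap N$ be the subgroup generated by the defects. Since $S$ centralizes $W$, the subgroup $Z$ is central in $S$. The map $x \mapsto s(x)Z$ is a surjective homomorphism $G \to S/Z$, and $\pi$ induces a left inverse to it. Thus $S \cap N = Z$ and $\pi : S \to G$ is a central extension.

As $G$ is centrally closed, there is a homomorphism $\phi : G \to S$ with $\pi(\phi(x)) = x$. Put $P = \phi(G)$. It remains to compare $P$ with $B$.

\begin{lemma}
\label{lem:close}
$|B^{12} \cap P| \ge |G|/K^{21}$.
\end{lemma}

\begin{proof}
Write $s(x) = \phi(x)z(x)$ with $z(x) \in Z$. Since $Z$ is central in $S$,
\[
  z(x)z(y)z(xy)^{-1} = s(x)s(y)s(xy)^{-1} \in W.
\]
Hence there is some $w \in W \cap Z$ such that
\[
  \Prob_{x,y}\big(z(x)z(y) = w\,z(xy)\big) \ge K^{-20}.
\]
The group $Z$ is abelian. Let $\widehat Z$ be its compact dual, with Haar probability measure. By orthogonality the probability above equals
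\[
  \int_{\widehat Z} \overline{\chi(w)}\ \E_{x,y}\, \chi(z(x))\,\chi(z(y))\,\overline{\chi(z(xy))}\ d\chi .
\]
By Lemma~\ref{lem:mixing}(2), replacing $xy$ with a third independent variable $t$ changes the integrand by at most $\deg(G)^{-1/2} \le K^{-21}$. Therefore
\[
  \Prob_{x,y,t}\big(z(x)z(y) = w\,z(t)\big) \ge K^{-20} - K^{-21} \ge K^{-21}.
\]
Fixing suitable $x$ and $y$, we find that $z$ is constant on a set $T \subset G$ with $|T| \ge |G|/K^{21}$. Fix $t_0 \in T$. As $t$ runs over $T$, the elements $s(t_0)^{-1}s(t) = \phi(t_0^{-1}t)$ are distinct and lie in $B^{12} \cap P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
By construction $\pi : P \to G$ is an isomorphism. By Lemmas~\ref{lem:basic}(3) and~\ref{lem:close}, the number of left cosets of $P$ meeting $B$ is at most
\[
  \frac{K^{12}|B|}{|B^{12} \cap P|} \le K^{34}.
\]
By Lemmas~\ref{lem:basic}(2) and~\ref{lem:close} we have $|B^2 \cap P| \ge |P|/K^{32}$, so Lemma~\ref{lem:mixing}(3) gives $P = (B^2 \cap P)^3 \subset B^6$.

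Finally, let $b \in B$. Then $P^b \subset B^8$, and by Lemma~\ref{lem:basic}(1) the set $B^8$ meets at most $K^{41}$ left cosets of $P$. So $P^b \cap P$ has index at most $K^{41} < \deg(G)$ in $P^b \cong G$. Hence $P^b = P$, and $P \trianglelefteq \gen B$.
\end{proof}

\section{Main proof part 2: subgroups to homomorphisms}
\label{sec:part2}

Until Section~\ref{sec:simple}, $G$ is a finite centrally closed group with $\deg(G) \ge D > 1$, and $f : G \to H$ is arbitrary. For $X \subset G$ we write
\[
  A_X = \{(x, f(x)) : x \in X\} \subset G \times H.
\]
Let $C_1 = C_0 + 1$, where $C_0$ is the constant in Theorem~\ref{thm:BSG}.

\subsection{Decomposing the graph}

\begin{lemma}
\label{lem:one-piece}
Let $0 < \eta \le 1$ and $K = (2/\eta)^{C_1}$, and suppose that $D > K^{129}$. If $E(A_X) \ge \eta|G|^3$ then $f$ agrees with an affine homomorphism $G \to H$ on at least $|G|/K^{35}$ points of $X$.
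\end{lemma}

\begin{proof}
We have $E(A_X) \ge \eta|A_X|^3$. Also $|A_X|^3 \ge E(A_X)$, so $|A_X| \ge \eta|G|$. By Theorem~\ref{thm:BSG} there are a $K$-approximate subgroup $B$ of $G \times H$ and an element $g$ such that $|B| \le K|G|$ and $|A_X \cap gB| \ge |G|/K$.

Let $\pi : G \times H \to G$ be the first projection. It is injective on $A_X$, so $|\pi(B)| = |\pi(gB)| \ge |G|/K$. By Proposition~\ref{prop:closed}, the set $gB$ is covered by $K^{34}$ left cosets of the graph of a homomorphism $G \to H$. One of these cosets contains at least $|G|/K^{35}$ points of $A_X$, and it is the graph of an affine homomorphism.
\end{proof}

\begin{proposition}
\label{prop:decomposition}
Let $\eta = 2D^{-1/(400C_1)}$. There are a partition $G = X_0 \cup X_1 \cup \dots \cup X_m$ and distinct affine homomorphisms $\psi_1, \dots, \psi_m : G \to H$ such that
\begin{enumerate}[(1)]
\item $m \le D^{1/10}$,
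\item $f = \psi_i$ on $X_i$ for $1 \le i \le m$,
\item $E(A_{X_0}) \le \eta|G|^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\eta > 1$ take $m = 0$. Otherwise Lemma~\ref{lem:one-piece} applies with $K = D^{1/400}$. Begin with $X = G$. As long as $E(A_X) > \eta|G|^3$, take the affine homomorphism supplied by the lemma, and remove from $X$ all the points at which it agrees with $f$. Each step removes at least $|G|/K^{35}$ points, so we stop after at most $K^{35} \le D^{1/10}$ steps. Let $X_0$ be the set that remains. The maps are distinct because each agrees with $f$ at a point where none of the earlier ones does.
\end{proof}

\subsection{Counting accepted pairs}

Call a triple $(\psi_1, \psi_2, \psi_3)$ of affine homomorphisms \emph{compatible} if $\psi_1(x)\psi_2(y) = \psi_3(xy)$ for all $x, y \in G$. Setting $y = 1$, we see that $\psi_3$ is then determined by $\psi_1$ and $\psi_2$.

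\begin{lemma}
\label{lem:compatible}
If $(\psi_1, \psi_2, \psi_3)$ is not compatible then
\[
  \Prob_{x,y}\big(\psi_1(x)\psi_2(y) = \psi_3(xy)\big) \le 1/D.
\]
\end{lemma}

\begin{proof}
Write $\psi_1(x) = h_1\phi_1(x)$, $\psi_2(x) = \phi_2(x)h_2$, and $\psi_3(x) = h_3\phi_3(x)$, where the $\phi_i$ are homomorphisms. The equation is equivalent to
\[
  \phi_3(x)^{-1}\,(h_3^{-1}h_1)\,\phi_1(x) = \phi_3(y)\,h_2^{-1}\,\phi_2(y)^{-1}.
\]
The two sides are independent, and each is uniformly distributed on an orbit of an action of $G$ on the set $H$. Such an orbit is a single point or has more than $D$ points. If either orbit has more than $D$ points then the probability is less than $1/D$. Otherwise both sides are constant, and since the triple is not compatible the probability is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:reduce-main} we may assume that $G$ is centrally closed. Take the decomposition in Proposition~\ref{prop:decomposition}, and write $A = A_G$ and $A_0 = A_{X_0}$. Accepted pairs $(x,y)$ correspond to solutions of $a_1a_2 = a_3$ in $A$.

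First we discard the solutions that involve $A_0$. By Cauchy--Schwarz and Lemma~\ref{lem:energy}, the number with $a_1 \in A_0$ is
\[
  \langle 1_{A_0} * 1_A, 1_A\rangle \le \big(E(A_0)E(A)\big)^{1/4}|G|^{1/2} \le \eta^{1/4}|G|^2 .
\]
The numbers with $a_2 \in A_0$ and with $a_3 \in A_0$ are $\langle 1_A * 1_{A_0}, 1_A\rangle$ and $\langle 1_{A_0} * 1_{A^{-1}}, 1_A\rangle$, and they satisfy the same bound.

Now let $\alpha_i = |X_i|/|G|$ and $\alpha = \max_{1 \le i \le m}\alpha_i$, with $\alpha = 0$ if $m = 0$. For $1 \le i,j,k \le m$, let $\delta_{ijk}$ be the probability that $(x,y)$ is accepted and $(x, y, xy) \in X_i \times X_j \times X_k$. If $(\psi_i, \psi_j, \psi_k)$ is not compatible then $\delta_{ijk} \le 1/D$ by Lemma~\ref{lem:compatible}. If it is compatible then $\delta_{ijk} \le \alpha_i\alpha_j\alpha_k + D^{-1/2}$ by Lemma~\ref{lem:mixing}(2). The maps $\psi_k$ are distinct, so each pair $(i,j)$ is compatible with at most one $k$. Therefore
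\[
  \acc(f) \le 3\eta^{1/4} + m^3D^{-1/2} + \alpha\sum_{i,j=1}^m \alpha_i\alpha_j
  \le 3\eta^{1/4} + D^{-1/5} + \alpha .
\]
Some affine homomorphism agrees with $f$ on a proportion at least $\alpha$ of $G$, so the proof is complete.
\end{proof}

\subsection{Simple groups}
\label{sec:simple}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
Let $D = \deg(G)$, and let $C_2D^{-c}$ be the error term in Theorem~\ref{thm:main}, where we may assume $C_2 \ge 1 \ge c$.

(1) If $\delta \ge 2C_2D^{-c}$ then the theorem gives agreement at least $\delta/2$. Otherwise $D \le (2/\delta)^{O(1)}$. The bounds of Landazuri and Seitz~\cite{LS} give $|G| \le D^{O(r)}$, so in this case it is enough to take a constant map with agreement at least $1/|G|$.

(2) Since $f$ is injective, a constant map has agreement at most $1/|G| < D^{-c}$. So if $\delta \ge (C_2+1)D^{-c}$ then the affine homomorphism given by the theorem is not constant, and there is a nontrivial homomorphism $\phi : \tG \to H$. Its kernel is a proper normal subgroup of $\tG$. As $\tG$ is perfect and $G$ is simple, this kernel lies in $\ker\sigma$. Thus $\phi(\tG)$ maps onto $G$. Since $|H| = |G|$, it follows that $H = \phi(\tG) \cong G$.
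\end{proof}

\section{Normal closures of quasirandom subgroups}
\label{sec:closure}

In this section we keep the hypotheses of Theorem~\ref{thm:closure}. Let $G = \gen A$, which may be infinite, and let $D = \deg(L)$. We may assume that $L \ne 1$. The first lemma is the argument of~\cite{EMPS} mentioned in the introduction.

\begin{lemma}
\label{lem:conjugates}
Every $G$-conjugate of $L$ is contained in $A^6$.
\end{lemma}

\begin{proof}
Suppose that a conjugate $M$ of $L$ is contained in $A^8$. By Lemma~\ref{lem:tripling}, $|A^2 \cap M| \ge |M|/K^7$. Since $D > K^{21}$, Lemma~\ref{lem:mixing}(3) gives $M = (A^2 \cap M)^3 \subset A^6$. Then $M^a \subset A^8$ for every $a \in A$. The lemma follows by induction on the length of the conjugating element.
\end{proof}

Define an operator $T$ on $\ell^2(G)$ by
\[
  (Tv)(x) = \frac1{|A|}\sum_{a \in A} v(xa).
\]
It is self-adjoint and commutes with left translations. For a finite subgroup $M \le G$, let $\Pi_M$ be the orthogonal projection onto the functions invariant under left translation by $M$. Its kernel consists of the functions with sum zero on each coset $Mx$. Put $\eps = (K^5/D)^{1/2}$, so that $\eps < K^{-8}$.

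\begin{lemma}
\label{lem:norm}
If $M$ is a conjugate of $L$ and $v \in \ker\Pi_M$ then $\|Tv\|_2 \le \eps\|v\|_2$.
\end{lemma}

\begin{proof}
Let $Y$ be a set of representatives for the cosets $Mx$. For $u \in \ell^2(G)$ and $y \in Y$, define $u_y : M \to \C$ by $u_y(g) = u(gy)$. For $y, y' \in Y$ let $S_{y',y} = M \cap y'Ay^{-1}$. Then for any $w \in \ell^2(G)$,
\[
  |A|\,\langle Tv, w\rangle = \sum_{y, y' \in Y}\ \sum_{g \in M} \overline{w_{y'}(g)} \sum_{s \in S_{y',y}} v_y(gs).
\]
Each $v_y$ has mean zero, so Lemma~\ref{lem:mixing}(1) gives
\[
  |A|\,|\langle Tv, w\rangle| \le \sum_{y,y' \in Y} \kappa_{y',y}\,\|v_y\|_2\|w_{y'}\|_2,
  \qquad \kappa_{y',y} = \big(|M|\,|S_{y',y}|/D\big)^{1/2}.
\]
Since $A$ is symmetric, so is the matrix $\kappa$. It therefore suffices to show that its row sums are at most $\eps|A|$.

Fix $y'$. Every element of $y'A$ can be written uniquely as $sy$ with $s \in M$ and $y \in Y$, so $\sum_y |S_{y',y}| = |A|$. By Lemmas~\ref{lem:conjugates} and~\ref{lem:tripling}, the number of $y$ with $S_{y',y} \ne \emptyset$ is
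\[
  \frac{|My'A|}{|M|} = \frac{|M^{y'}A|}{|M|} \le \frac{|A^7|}{|M|} \le \frac{K^5|A|}{|M|}.
\]
By Cauchy--Schwarz, $\sum_y \kappa_{y',y} \le (K^5/D)^{1/2}|A|$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Let $N$ be the normal closure of $L$ in $G$, and let $Q$ be the spectral projection of $T$ associated with the set $\{\lambda : |\lambda| > \eps\}$. Let $M$ be a conjugate of $L$. The projection $\Pi_M$ commutes with $T$, and hence with $Q$. By Lemma~\ref{lem:norm}, $Q$ vanishes on $\ker\Pi_M$, so $Q = Q\Pi_M = \Pi_MQ$. This holds for every conjugate $M$. Thus every function in the range of $Q$ is invariant under left translation by $N$.

Now let $F = T^2 1_A$. This function is nonnegative, is supported on $A^3$, and has sum $|A|$. Hence $F(x_0) \ge 1/K$ for some $x_0$. Write
\[
  F = QT^2 1_A + T^2(1-Q)1_A .
\]
The first term is $N$-invariant. For the second, note that $\|Tv\|_\infty \le |A|^{-1/2}\|v\|_2$ for every $v$, so
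\[
  \|T^2(1-Q)1_A\|_\infty \le |A|^{-1/2}\,\|T(1-Q)1_A\|_2 \le \eps .
\]
It follows that $F(gx_0) \ge 1/K - 2\eps > 0$ for all $g \in N$. Therefore $Nx_0 \subset A^3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
Suppose that $|A^3| < \frac12\deg(L)^{1/21}|A|$, and put $K = 2|A^3|/|A|$. Then $K \ge 2$ and $\deg(L) > K^{21}$. The normal closure of $L$ is $G$, so Theorem~\ref{thm:closure} gives $A^3 = G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agr} K. Agrawal, \emph{Small doubling in nilpotent groups of bounded exponent}, arXiv:2612.50746.

\bibitem{Asch} M. Aschbacher, \emph{Finite group theory}, 2nd ed., Cambridge University Press, 2000.

\bibitem{BNP} L. Babai, N. Nikolov, and L. Pyber, \emph{Product growth and mixing in finite groups}, Proc. 19th ACM--SIAM Symposium on Discrete Algorithms (2008), 248--257.

\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H\aa stad, M. Kiwi, and M. Sudan, \emph{Linearity testing in characteristic two}, IEEE Trans. Inform. Theory \textbf{42} (1996), 1781--1795.

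\bibitem{BCLR} M. Ben-Or, D. Coppersmith, M. Luby, and R. Rubinfeld, \emph{Non-abelian homomorphism testing, and distributions close to their self-convolutions}, Random Structures Algorithms \textbf{32} (2008), 49--70.

\bibitem{BLR} M. Blum, M. Luby, and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993), 549--595.

\bibitem{BGT-linear} E. Breuillard, B. Green, and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011), 774--819.

\bibitem{BGT} E. Breuillard, B. Green, and T. Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 115--221.

\bibitem{Dra} A. Dr\'apal, \emph{How far apart can the group multiplication tables be?}, European J. Combin. \textbf{13} (1992), 335--343.

\bibitem{EMPS} S. Eberhard, B. Murphy, L. Pyber, and E. Szab\'o, \emph{Growth in linear groups}, arXiv:2107.06674.

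\bibitem{FK} K. Fujiwara and M. Kapovich, \emph{On quasihomomorphisms with noncommutative targets}, Geom. Funct. Anal. \textbf{26} (2016), 478--519.

\bibitem{Gow} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. \textbf{17} (2008), 363--387.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) \textbf{201} (2025), 515--549.

\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{35} (2026), 1--33.

\bibitem{GH} W. T. Gowers and O. Hatami, \emph{Inverse and stability theorems for approximate representations of finite groups}, Sb. Math. \textbf{208} (2017), 1784--1817.

\bibitem{HW} J. H\aa stad and A. Wigderson, \emph{Simple analysis of graph tests for linearity and PCP}, Random Structures Algorithms \textbf{22} (2003), 139--160.

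\bibitem{Hel} H. A. Helfgott, \emph{Growth in groups: ideas and perspectives}, Bull. Amer. Math. Soc. \textbf{52} (2015), 357--413.

\bibitem{ILY} G. Ivanyos, F. Le Gall, and Y. Yoshida, \emph{On the distance between non-isomorphic groups}, European J. Combin. \textbf{33} (2012), 474--476.

\bibitem{LS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Princeton University Press, 1971.

\bibitem{MR} T. Mittal and S. Roy, \emph{A general framework for low soundness homomorphism testing}, arXiv:2509.05871.

\bibitem{MoRu} C. Moore and A. Russell, \emph{Approximate representations, approximate homomorphisms, and low-dimensional embeddings of groups}, SIAM J. Discrete Math. \textbf{29} (2015), 182--197.

\bibitem{PS} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016), 95--146.

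\bibitem{Sam} A. Samorodnitsky, \emph{Low-degree tests at large distances}, Proc. 39th ACM Symposium on Theory of Computing (2007), 506--515.

\bibitem{Tao} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008), 547--594.

\bibitem{Quant} \emph{The quantitative structure of approximate groups}, preprint, arXiv:2612.19666.

\end{thebibliography}

\end{document}
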